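# Kalai's reconstruction conjectures for affine stresses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a simplicial $d$-polytope and let $2\le k\le d/2$. We prove that the $(k-1)$-skeleton of $P$ and its space of affine $k$-stresses determine the combinatorial type of $P$. This was conjectured by Kalai in 1994 and was known for all polytopes only when $k=2$. We also prove that the affine $k$-stresses determine $P$ up to affine equivalence if $P$ has no missing faces of dimension at least $d-k+1$. Here the new case is $d=2k$. It includes the last open case, $d=4$, of a second conjecture of Kalai. The proofs decompose stresses into higher-dimensional wheels and exploit the choice of the centre of projection.

## 1. Introduction

Let $P\subset\mathbb R^d$ be a simplicial $d$-polytope with vertices $p_v$ $(v\in V)$ and boundary complex $\Delta$. A *missing face* is a minimal non-face of $\Delta$. Its dimension is its cardinality minus one.

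Put $R=\mathbb R[x_v:v\in V]$, $x_\sigma=\prod_{v\in\sigma}x_v$ and $\ell=\sum_v x_v$. For a complex $K$ on $V$, let $I_K=(x_\sigma:\sigma\notin K)$. For an affine function $f$ on $\mathbb R^d$, write
$$\hat f=\sum_v f(p_v)x_v .$$
These linear forms make up a $(d+1)$-dimensional space $L=L(P)$, which determines $P$ up to affine equivalence.

An *affine $k$-stress* on $K$ is a linear functional $\lambda:R_k\to\mathbb R$ vanishing on $(I_K+(L))_k$. This is Lee's definition [L], as used in [NZ1, NZ2, MNZ], where $\lambda$ is written as the polynomial $\sum_a\lambda(x^a)x^a/a!$. We write $\mathrm{Str}_k(P)$ for the space of affine $k$-stresses on $\Delta$. The numbers $\lambda(x_\sigma)$ with $|\sigma|=k$ are the *weights*, or squarefree part, of $\lambda$.

Affine 1-stresses are the affine dependencies of the vertices. Affine 2-stresses are the classical equilibrium stresses of the graph of $P$.

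### The conjectures and previous results

Throughout, $2\le k\le d/2$.

**Conjecture A** (Kalai [K, Conjecture 7], as stated in [NZ2, Conjecture 1.1]). The $(k-1)$-skeleton of $P$ and $\mathrm{Str}_k(P)$ determine the combinatorial type of $P$.

**Conjecture B** (Kalai for $k=2$, Novik and Zheng in general; [NZ2, Conjecture 1.2]). If $P$ has no missing faces of dimension $\ge d-k+1$, then $\mathrm{Str}_k(P)$ determines $P$ up to affine equivalence.

Conjecture A interpolates between Gale duality and the theorem of Perles and Dancis [D] that the $\lfloor d/2\rfloor$-skeleton determines $\Delta$. To my knowledge, the best previous results are the following.

- Novik and Zheng [NZ1] proved Conjecture A for $k=2$, and for $k$-neighborly polytopes.
- Cruickshank, Jackson and Tanigawa [CJT] proved Conjecture B for $k=2$ and generic vertex coordinates.
- Novik and Zheng [NZ2] proved both conjectures for polytopes with no missing faces of dimension $\ge d-2k+2$.
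- Murai, Novik and Zheng [MNZ] proved Conjecture B for $d>2k$. This also gives Conjecture A for the polytopes it covers. They left the case $d=2k$ open, including $d=4$.

### New results

**Theorem 1.** Let $P,P'$ be simplicial $d$-polytopes with the same vertex labels and the same $(k-1)$-skeleton.

(a) If $\mathrm{Str}_k(P)=\mathrm{Str}_k(P')$, then $P$ and $P'$ have the same boundary complex.

(b) If $d>2k$, it suffices that the two stress spaces have the same set of weight vectors.

**Theorem 2.** Suppose that $P$ has no missing faces of dimension $\ge d-k+1$. Then every simplicial $d$-polytope $P'$ with the same vertex labels and with $\mathrm{Str}_k(P')=\mathrm{Str}_k(P)$ is affinely equivalent to $P$.

Thus Conjectures A and B hold for all $k$ and $d$. In particular, a simplicial 4-polytope with no missing faces of dimension $\ge3$ is determined up to affine equivalence by its equilibrium stresses.

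Part (b) concerns the stronger form of Conjecture A in which only the weights are given [NZ1, Conjecture 1.1]. I do not prove that form for $d=2k\ge6$. Nor do I address the further strengthenings to sign vectors proposed in [NZ1].

The argument of [MNZ] shows that all lower-degree stresses are spanned by derivatives of $k$-stresses. This fails for $d=2k$. The free sum of three triangles has $d=6$ and stress spaces of dimensions $1,2,3,1$, so the first derivatives of its 3-stress cannot span its 2-stresses. See [NZ3, §6] for counterexamples to related conjectures.

### Method

Our decomposition of stresses resembles the wheel decomposition of Igamberdiev and Schulz [IS, Theorems 5 and 8]. They write a stress on a triangulated 2-sphere as a combination of atomic stresses on vertex stars, and then work with the coefficients of that combination. They also transport stresses by rescaling along rays [IS, Lemma 7].

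In higher dimensions, the wheel decomposition is the duality between stresses and the face ring developed by McMullen and Lee [M2, L]. We use this duality in two ways.

For Theorem 1, we place the centre inside a missing face and decompose an associated stress into wheels. The coefficients serve as a test polynomial certifying that the face is missing. The plan of testing a stress against a supporting hyperplane comes from [NZ1, §4]. Summing Hodge–Riemann inequalities over vertex links is a device of McMullen [M1].

For Theorem 2, we let the centre move. Sliding it toward a vertex only rescales the star of that vertex. This forces the eigenvalues of a certain operator on wheel coefficients to be affine functions of the centre.

## 2. Wheel decompositions

For a functional $\lambda$ on $R_j$ and $g\in R_i$, let $g\lambda$ be the functional $a\mapsto\lambda(ga)$ on $R_{j-i}$. If $\lambda$ is an affine stress, then so is $g\lambda$.

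Choose a *centre* $o\in\operatorname{int}P$, and put
$$L_o=\{\hat f:f(o)=0\},\qquad A=A_o=R/(I_\Delta+(L_o))=\bigoplus_{j=0}^d A^j .$$
Then $L=L_o\oplus\mathbb R\ell$, and
$$\hat f=f(o)\,\ell\quad\text{in }A_o. \tag{1}$$

We use the following standard facts [M1, T, FK].

**(CM)** A basis of $L_o$ is a regular sequence on $R/I_\Delta$.

**(PD)** There is an isomorphism $\deg:A^d\to\mathbb R$ with $\deg x_\sigma=|\det(p_v-o:v\in\sigma)|^{-1}$ for every facet $\sigma$. The pairing $\deg(ab)$ between $A^j$ and $A^{d-j}$ is perfect.

For a face $\tau\in\Delta$, possibly empty, put $D=d-|\tau|$ and let $0\le j\le D/2$.

**(St)** $A/\operatorname{Ann}(x_\tau)=R/(I_{\operatorname{st}\tau}+(L_o))$, where $\operatorname{st}\tau=\{\sigma:\sigma\cup\tau\in\Delta\}$.

**(HL)** Multiplication by $\ell^{D-2j}$ is a bijection $x_\tau A^j\to x_\tau A^{D-j}$.

**(HR)** If $z\in A^j$, $x_\tau z\ne0$ and $\ell^{D-2j+1}x_\tau z=0$, then
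$$(-1)^j\deg(\ell^{D-2j}x_\tau z^2)>0 .$$

The last three facts are Poincaré duality, hard Lefschetz and the Hodge–Riemann relations for the simple $D$-polytope dual to $\tau$ in the polar of $P-o$. In particular, $\ell$ is injective on $A^j$ for $j<d/2$.

By (PD), every functional on $A^j$ has the form
$$a\mapsto\deg(\xi a)\quad\text{for a unique }\xi\in A^{d-j}. \tag{2}$$
We call (2) its *wheel decomposition*. Indeed, $\xi$ is a combination of monomials $x_\tau$, and the functional belonging to $x_\tau$ lives on the star of $\tau$. For $d=3$ and $j=2$, the functionals are the CDV matrices of [IS], and those belonging to the $x_v$ are their atomic matrices, up to sign.

The functional (2) is an affine stress exactly when $\ell\xi=0$. A linear form $y$ annihilates it exactly when $y\xi=0$.

We also note that **the vertices of a missing face are affinely independent.** Otherwise a Radon partition would give two disjoint faces of $P$ whose convex hulls meet.

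## 3. A stress that detects a missing face

**Proposition 3.** Let $M$ be a missing face of $P$, let $m=|M|$, and suppose that
$$2\le j\le m\le d-j+1 .$$
There is an affine $j$-stress $\lambda$ on $\Delta\cup\{M\}$ such that $y\lambda\neq0$ for every linear form
$$y=\sum_{v\notin M}y_vx_v\quad\text{with all }y_v>0 .$$
If $j<m$, then $\lambda\in\mathrm{Str}_j(P)$.

*Proof.* Let $o$ be the barycentre of the points $p_v$, $v\in M$. A proper face of $P$ containing $o$ would contain all these points. Since proper faces are simplices and $M\notin\Delta$, the point $o$ is interior. We work in $A=A_o$.

**The stress.** Let $e_i:R_i\to\mathbb R$ be evaluation at the indicator vector of $M$. Then
$$x_ve_i=\begin{cases}e_{i-1},&v\in M,\\0,&v\notin M,\end{cases}\qquad \hat f e_i=mf(o)\,e_{i-1}.$$
The functional $e_i$ vanishes on $I_{\Delta\cup\{M\}}$, and for $i<m$ it vanishes on $I_\Delta$. So $e_{m-1}$ is a functional on $A^{m-1}$. Let
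$$e_{m-1}(a)=\deg(\zeta a),\qquad \zeta\in A^{d-m+1},$$
be its wheel decomposition. Then $x_v\zeta=0$ for all $v\notin M$.

Choose $\tau\subset M$ with $|\tau|=m-j$. It is a face. Put $r=d-m-j+1\ge0$. With $D=d-|\tau|$ we have
$$D-2(j-1)=r+1,\qquad D-(j-1)=d-m+1 .$$
By (HL) there is $z\in R_{j-1}$ such that
$$\ell^{r+1}x_\tau z=m\,x_\tau\zeta\quad\text{in }A. \tag{3}$$
Define
$$\lambda(a)=e_j(a)-\deg(\ell^r x_\tau z\,a)\qquad(a\in R_j).$$
Both terms vanish on $I_{\Delta\cup\{M\}}+(L_o)$. For $b\in R_{j-1}$, equation (3) gives
$$\lambda(\ell b)=m\,e_{j-1}(b)-m\,e_{m-1}(x_\tau b)=0 .$$
Thus $\lambda$ is an affine stress on $\Delta\cup\{M\}$. If $j<m$, it is a stress on $\Delta$.

**Local signs.** For $v\notin M$, put
$$c_v=(-1)^{j-1}\deg(\ell^r x_\tau x_vz^2).$$
If $x_\tau x_vz=0$ in $A$, then $c_v=0$. Otherwise $\tau\cup\{v\}$ is a face. By (3), $\ell^{r+1}x_\tau x_vz=0$. Since $(D-1)-2(j-1)=r$, applying (HR) to this face gives $c_v>0$.

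**Some $c_v$ is positive.** Suppose not. Then $\xi=x_\tau z\in A$ is annihilated by every $x_v$ with $v\notin M$.

For $u\in M$, affine independence gives an affine function $f$ with $f(p_u)=1$ that vanishes at the other vertices of $M$. Since $f(o)=1/m$, equation (1) gives $\ell\xi=mx_u\xi$. Using this once for each $u\in M\setminus\tau$, we obtain
$$\ell^j\xi=m^jx_{M\setminus\tau}\,\xi=m^jx_Mz=0 .$$
On the other hand, (3) gives
$$\deg(\ell^{r+j}\xi)=m\,e_{m-1}(x_\tau\ell^{j-1})=m^j\ne0 ,$$
a contradiction.

**Conclusion.** If $y$ is as in the statement, then $e_j(yz)=0$. Hence
$$(y\lambda)(z)=(-1)^j\sum_{v\notin M}y_vc_v\ne0. \qquad\square$$

## 4. Proof of Theorem 1

Let $\Delta'$ be the boundary complex of $P'$, and suppose that $\Delta\ne\Delta'$. Choose a smallest set $M$ belonging to exactly one of them. By symmetry, assume $M\in\Delta'\setminus\Delta$. Then $M$ is a missing face of $\Delta$. We claim that $m=|M|$ satisfies
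$$k+1\le m\le\lfloor d/2\rfloor+1. \tag{4}$$

The lower bound holds because the $(k-1)$-skeleta agree. The upper bound is Dancis's argument [D]. The induced subcomplex $\Delta[M]$ is an $(m-2)$-sphere, whereas $\Delta'[M]$ is a simplex. By Alexander duality,
$$\tilde H_{d-m}(\Delta[V\setminus M])\ne0,\qquad \tilde H_{d-m}(\Delta'[V\setminus M])=0 .$$
These groups depend only on faces with at most $d-m+2$ vertices. The minimality of $M$ therefore gives $m\le d-m+2$, proving (4).

Since $M$ is a face of $P'$, a supporting affine function gives a linear form
$$y\in L(P'),\qquad y_v=0\ \ (v\in M),\qquad y_v>0\ \ (v\notin M). \tag{5}$$

### Part (a)

By (4), $k<m\le d-k+1$. Proposition 3 with $j=k$ gives $\lambda\in\mathrm{Str}_k(P)$ with $y\lambda\ne0$. But $\lambda\in\mathrm{Str}_k(P')$ and $y\in L(P')$, so $y\lambda=0$. This is a contradiction. $\square$

### Part (b)

The following is a version of Lee's reduction to squarefree monomials [L]. The support of a monomial is the set of vertices whose variables divide it.

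**Lemma 4.** Let $U\subseteq V$, and let $\nu$ be a functional on $R_j$ annihilated by $L(P)$. Suppose that, for every monomial $a$ with $\nu(a)\neq0$, the vertices in $U\cup\operatorname{supp}a$ are affinely independent. Then for each such $a$ there is a $j$-set $\sigma$ with
$$\sigma\cap U=\emptyset,\qquad \sigma\supseteq\operatorname{supp}a\setminus U,\qquad\nu(x_\sigma)\ne0 .$$

*Proof.* If $a$ is squarefree and its support avoids $U$, we are done. Otherwise write $a=x_wb$ with $w\in C:=U\cup\operatorname{supp}b$. Note that $C=U\cup\operatorname{supp}a$. Choose an affine function $f$ with $f(p_w)=1$ that vanishes at the other vertices of $C$. Then
$$0=\nu(\hat fb)=\nu(a)+\sum_{t\notin C}f(p_t)\,\nu(x_tb).$$
So $\nu(x_tb)\neq0$ for some $t\notin C$. Replacing $a$ by $x_tb$ strictly enlarges the part of the support outside $U$. Repeat. $\square$

With $U=\emptyset$, the lemma shows that a stress of a given polytope is determined by its weights. Under the hypothesis of (b) there is therefore a weight-preserving linear bijection
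$$\mathrm{Str}_k(P)\to\mathrm{Str}_k(P'),\qquad\lambda\mapsto\lambda' .$$

Since $d>2k$, inequality (4) gives $k+1\le m\le d-k$. Apply Proposition 3 to $P$ with $j=k+1$. We obtain an affine $(k+1)$-stress $\mu$ on $\Gamma=\Delta\cup\{M\}$ with $y\mu\neq0$, where $y$ is as in (5).

Put $\mu_v=x_v\mu$. Since $m>k$, we have $\mu_v\in\mathrm{Str}_k(P)$. We claim that
$$x_u\mu_v'=x_v\mu_u'\qquad(u,v\in V). \tag{6}$$

Let $u\ne v$ and $\nu=x_u\mu'_v-x_v\mu'_u$. This functional is annihilated by $L(P')$. If a $(k-1)$-set $\sigma$ avoids $u$ and $v$, then
$$\nu(x_\sigma)=\mu(x_vx_ux_\sigma)-\mu(x_ux_vx_\sigma)=0 .$$
So Lemma 4, applied to $P'$ and $U=\{u,v\}$, gives $\nu=0$ once we verify its independence hypothesis.

Suppose that $\nu(a)\neq0$ for a monomial $a$, say $\mu'_v(x_ua)\neq0$. Lemma 4 with $U=\emptyset$ gives a $k$-set $\rho\supseteq\operatorname{supp}(x_ua)$ with
$$\mu(x_vx_\rho)=\mu'_v(x_\rho)\ne0 .$$
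Thus $\operatorname{supp}a\cup\{u,v\}$ is a face of $\Gamma$. It has at most $k+1$ elements, so all its proper subsets lie in $\Delta'$. It is therefore a face or a missing face of $\Delta'$, and is affinely independent in $P'$. This proves (6).

For every $v$, equation (6) now gives
$$x_v(y\mu)'=\sum_u y_u\,x_v\mu'_u=\sum_uy_u\,x_u\mu_v'=y\mu'_v=0 .$$
Hence $(y\mu)'=0$, and so $y\mu=0$. This contradiction proves (b). $\square$

## 5. Reduction of Theorem 2 to an identity

For the rest of the paper, fix a linear form $y=\sum y_vx_v$ such that
$$y\lambda=0\qquad\text{for all }\lambda\in\mathrm{Str}_k(P).$$
Equivalently, $yR_{k-1}\subseteq I_\Delta+(L)$.

We will show that $y\in L(P)$ under the hypothesis of Theorem 2. Applied to all $y\in L(P')$, this gives $L(P')\subseteq L(P)$. The two spaces have the same dimension, so the theorem follows.

For every centre $o$ we have $yA_o^{k-1}\subseteq\ell A_o^{k-1}$, and $\ell$ is injective on $A_o^{k-1}$. So there is a unique linear operator $T_o$ on $A_o^{k-1}$ with
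$$ya=\ell\,T_oa .$$

**Proposition 5.** There is a centre $o$ such that
$$x_uT_o(x_vc)=x_vT_o(x_uc)\qquad\text{for all }u,v\in V,\ c\in A_o^{k-2}. \tag{7}$$

Multiplying either side of (7) by $\ell$ gives $yx_ux_vc$. If $d>2k$, then $\ell$ is injective on $A_o^k$, so the proposition is immediate. The case $d=2k$ is proved in Section 6.

*Proof of Theorem 2, given Proposition 5.* Consider the multilinear form on $R_1$ defined by
$$\Psi(a_1,\dots,a_d)=\deg\big(T_o(a_1\cdots a_{k-1})\,a_k\cdots a_d\big).$$
It is symmetric in the first $k-1$ arguments and in the last $d-k+1$. By (7), it is also invariant under exchanging $a_{k-1}$ and $a_k$. It is therefore symmetric, and defines a functional $\Psi$ on $R_d$ with
$$\Psi(ab)=\deg(T_o(a)\,b)\qquad(a\in R_{k-1},\ b\in R_{d-k+1}).$$

By the hypothesis on missing faces, the ideal $J=I_\Delta+(L_o)$ is generated in degrees at most $d-k+1$. Hence $J_d=R_{k-1}J_{d-k+1}$, and $\Psi$ vanishes on $J_d$. Since $A_o^d$ is one-dimensional, $\Psi=t\cdot\deg$ for some $t\in\mathbb R$.

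By (PD), $T_o=t\cdot\mathrm{id}$. Thus $y-t\ell$ annihilates $A_o^{k-1}$, and hence $A_o^{d-1}$. By (PD) again, $y=t\ell$ in $A_o^1=R_1/L_o$. So $y\in L$. $\square$

## 6. Proof of Proposition 5 for $d=2k$

No assumption on missing faces is needed in this section.

### 6.1. No $k$-stress lies in a hyperplane

**Lemma 6.** Let $h$ be a nonzero affine function, and let $\lambda\in\mathrm{Str}_k(P)$. If $x_v\lambda=0$ whenever $h(p_v)\ne0$, then $\lambda=0$.

*Proof.* Let $W=\{v:h(p_v)=0\}$. If $h$ has no zero in $\operatorname{int}P$, then $W$ is a face, possibly empty. In that case $L$ and the variables $x_v$, $v\notin W$, span $R_1$. They all annihilate $\lambda$, so $\lambda=0$.

Otherwise choose a centre $o$ with $h(o)=0$. Choose coordinates in which $o$ is the origin and $h$ is the last coordinate. We need the following locality property of the degree map.

> (∗) Let $a$ be a monomial of degree $d$ with support $\rho$. If $\rho\cup\{v\}\notin\Delta$, then $\deg a$ does not change under a small displacement of $p_v$.

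This is clear if $\rho\notin\Delta$, and it follows from (PD) if $\rho$ is a facet. In the remaining case, write $a=x_ub$ with $\operatorname{supp}b=\rho$. Choose a linear function $f$ with $f(p_u)=1$ that vanishes at the other vertices of $\rho$. In $A$ we have
$$a=-\sum_{w\notin\rho\cup\{v\}}f(p_w)\,x_wb .$$
Descending induction on $|\rho|$ proves (∗).

Consider configurations $q=(q_v)$ with every $q_v$ close to $p_v$, and with $q_v=p_v$ for $v\in W$. Each defines a polytope with boundary complex $\Delta$ and interior point $o$, on which $\lambda$ is still an affine stress. Write its wheel decomposition as $\lambda(a)=\deg_q(\xi_qa)$, where $\xi_q$ has degree $d-k=k$. Put
$$Q(q)=\deg_q(\xi_q^2).$$

We claim that $Q$ is constant. It suffices to compare configurations $q,q'$ that differ at one vertex $v\notin W$. We have $x_v\xi_q=0$. By (St), $\xi_q$ is represented by a polynomial $g$ whose monomials all have support outside $\operatorname{st}v$. By (∗),
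$$\deg_{q'}(ga)=\deg_q(ga)=\lambda(a)\qquad(a\in R_k).$$
So $g$ also represents $\xi_{q'}$, and $Q(q')=\lambda(g)=Q(q)$.

Now obtain $q$ from $p$ by multiplying the last coordinate by a number $s\ne1$ close to $1$. The algebra $A$ is unchanged, while $\deg_q=s^{-1}\deg_p$. Hence $\xi_q=s\xi_p$ and $Q(q)=sQ(p)$. It follows that $Q(p)=0$. Since $\ell\xi_p=0$, (HR) gives $\xi_p=0$. $\square$

### 6.2. Dependence on the centre

Let $N=R/I_\Delta$, regarded as a graded module over the polynomial ring $S=\operatorname{Sym}(L)$. For $g\in S$, let $g(o)$ be its value under $\hat f\mapsto f(o)$. A homogeneous element of $S$ that vanishes on a nonempty open set of centres is zero.

Choose homogeneous $b_1,\dots,b_s\in N$, of degrees $\delta_1,\dots,\delta_s$, lifting a basis of $N/LN=A_o/\ell A_o$. By (HL), all $\delta_i\le k$. Let $F=\bigoplus_i Sb_i$ be the free module on these elements, and consider the minimal free cover
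$$0\to Z\to F\to N\to0 .$$

Let $H_i=\operatorname{Tor}_i^S(N,\mathbb R)$. This is the Koszul homology of $L$ on $N$, and it is an $R$-module. By (CM), it equals the Koszul homology of the single element $\ell$ on $A_o$, for any centre $o$ [BH, §1.6]. Thus $H_2=0$, and there is an $R$-linear isomorphism
$$\iota_o:H_1\longrightarrow\ker(\ell:A_o\to A_o),\qquad\Big[\sum_i\theta_i\otimes\eta_i\Big]\longmapsto\sum_i\theta_i(o)\,\eta_i , \tag{8}$$
where $\theta_i\in L$, $\eta_i\in N$ and $\sum\theta_i\eta_i=0$. It lowers degrees by one.

Since $H_2=0$, the module $Z$ is free. We have $Z/LZ=H_1$, and $\ell$ is injective on $A_o^j$ for $j<k$. Hence $Z_j=0$ for $j\le k$, and we identify
$$F_j=N_j\qquad(j\le k).$$
Put
$$\mathcal H=Z_{k+1}=(H_1)_{k+1}.$$
For every centre, $\iota_o$ identifies this fixed vector space with $\ker(\ell:A_o^k\to A_o^{k+1})$. For $\eta\in\mathcal H$, the condition $x_w\iota_o(\eta)=0$ means that $x_w\eta=0$ in $H_1$, so it does not depend on $o$. By (2) and Lemma 6, for every nonzero affine function $h$,
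$$\eta\in\mathcal H,\quad x_w\eta=0\text{ whenever }h(p_w)\neq0\quad\Longrightarrow\quad\eta=0. \tag{9}$$

Let $G=\bigoplus_{\delta_i\le k-1}Sb_i\subseteq F$. For $z=\sum g_ib_i$, define
$$z(o)=\sum_i g_i(o)\,\ell^{k-\delta_i}b_i\in A_o^k\qquad(z\in F),$$
$$z[o]=\sum_i g_i(o)\,\ell^{k-1-\delta_i}b_i\in A_o^{k-1}\qquad(z\in G).$$
By (HL), the elements $\ell^{k-\delta_i}b_i$ form a basis of $A_o^k$. Likewise the elements $\ell^{k-1-\delta_i}b_i$ with $\delta_i\le k-1$ form a basis of $A_o^{k-1}$.

If $z\in F_j=N_j$ with $j\le k$, then $z(o)=\ell^{k-j}z$ by (1). Similarly, $z[o]=\ell^{k-1-j}z$ if $j\le k-1$. Writing $\eta\in\mathcal H$ as $\sum\theta_i\eta_i$ with $\eta_i\in F_k$ shows that $\eta(o)=\iota_o(\eta)$.

Multiplication by $x_u$ lifts to an $S$-linear map $X_u:G\to F$ of degree one, given by $X_ub_i=x_ub_i\in N_{\delta_i+1}=F_{\delta_i+1}$. Put $\mathsf T=\sum_u y_uX_u$. Since $yN_{k-1}\subseteq LN_{k-1}$, the map $\mathsf T$ sends $G$ into $G$. Checking on the $b_i$ gives
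$$(X_uz)(o)=x_u\,z[o],\qquad(\mathsf Tz)[o]=T_o(z[o])\qquad(z\in G). \tag{10}$$
In particular, in the above basis the matrix of $T_o$ depends polynomially on $o$.

### 6.3. The eigenspaces of $T_o$

For an affine function $f$, put
$$V_f=\{v:f(p_v)=y_v\}.$$
Let $\mathcal F$ be the set of those $f$ for which the vertices in $V_f$ affinely span $\mathbb R^d$. This set is finite.

**Lemma 7.** There is an open ball $O\subset\operatorname{int}P$ such that the following holds for all $o\in O$. The numbers $f(o)$, $f\in\mathcal F$, are distinct, and
$$A_o^{k-1}=\bigoplus_{f\in\mathcal F}E_f(o),\qquad E_f(o)=\ker(T_o-f(o)).$$
Moreover, $x_vE_f(o)=0$ for all $v\notin V_f$. Some of the summands may be zero.

*Proof.* **Rescaling a star.** Fix a vertex $v$, and let
$$\bar A_o=A_o/\operatorname{Ann}(x_v)=R/(I_{\operatorname{st}v}+(L_o)).$$
By (HL) with $D=2k-1$, the map $\ell:\bar A_o^{k-1}\to\bar A_o^k$ is bijective. Define $T_{o,v}=\ell^{-1}y$ on $\bar A_o^{k-1}$. The quotient map intertwines $T_o$ with $T_{o,v}$. So every eigenvalue of $T_{o,v}$ is an eigenvalue of $T_o$.

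For $t$ close to $1$, put $o_t=p_v+t(o-p_v)$. Let $\phi$ be the graded automorphism of $R$ that fixes $x_u$ for $u\ne v$ and sends $\ell$ to $\ell/t$. It preserves $I_{\operatorname{st}v}$, whose minimal generators do not involve $x_v$. It also fixes $y-y_v\ell$.

We can write
$$L_o=\{\hat g-g(o)\ell:\ g\text{ affine},\ g(p_v)=0\}.$$
For such $g$ we have $\phi(\hat g)=\hat g$ and $g(o_t)=t\,g(o)$. Hence $\phi(L_{o_t})=L_o$. So $\phi$ induces an isomorphism $\bar A_{o_t}\to\bar A_o$, and
$$\phi\,(T_{o_t,v}-y_v)\,\phi^{-1}=t\,(T_{o,v}-y_v). \tag{11}$$

**Choosing $O$.** Take a centre at which the number of distinct complex eigenvalues of $T_o$ is maximal. Nearby, this number and the multiplicities are constant. The distinct eigenvalues are then smooth functions of $o$. Indeed, an eigenvalue of multiplicity $n$ is a simple root of the $(n-1)$-st derivative of the characteristic polynomial.

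Inside this neighbourhood, choose a ball $O$ that avoids every proper affine subspace spanned by vertices, and on which the values $f(o)$, $f\in\mathcal F$, are distinct.

**Differentiating an eigenvalue.** Fix $o\in O$ and one of the eigenvalue functions $\kappa$. Let $E\subseteq A_o^{k-1}\otimes\mathbb C$ be the generalized eigenspace of $\kappa(o)$, and put $W=\{v:x_vE\ne0\}$.

If $v\in W$, then $E$ has nonzero image in $\bar A_o\otimes\mathbb C$, so $\kappa(o)$ is an eigenvalue of $T_{o,v}$. By (11), $y_v+t(\kappa(o)-y_v)$ is an eigenvalue of $T_{o_t}$. For $t$ close to $1$, continuity forces
$$\kappa(o_t)=y_v+t(\kappa(o)-y_v).$$
Differentiating at $t=1$ gives
$$y_v=\kappa(o)+d\kappa_o(p_v-o).$$
Therefore the real affine function
$$f(q)=\operatorname{Re}\big(\kappa(o)+d\kappa_o(q-o)\big)$$
satisfies $W\subseteq V_f$. Consequently $(y-\hat f)E=0$. By (1), $T_o$ acts on $E$ as the real scalar $f(o)$.

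It remains to show that $f\in\mathcal F$. If the vertices in $W$ did not affinely span $\mathbb R^d$, the choice of $O$ would give an affine function $h$ vanishing on them with $h(o)=1$. Then $\ell E=\hat hE=0$, contrary to (HL). $\square$

### 6.4. Proof of the identity

Fix $u,v\in V$ and $c\in N_{k-2}$. For $o\in O$, let $\pi_f$ be the projection onto $E_f(o)$ given by Lemma 7. It is a polynomial in $T_o$. Put
$$\varepsilon_f(o)=x_u\pi_f(x_vc)-x_v\pi_f(x_uc)\in A_o^k .$$
Since $T_o=\sum_f f(o)\pi_f$, it suffices to show that every $\varepsilon_f$ vanishes. We will show that $\varepsilon_f$ is given by a homogeneous rational function of degree $-1$ with no poles.

**Step 1: $\varepsilon_f$ takes values in $\mathcal H$.** For $a,b\in A_o^{k-1}$ we have $\ell\,T_o(a)b=yab=\ell\,aT_o(b)$. Hence $\ell\,\pi_f(a)b=\ell\,a\pi_f(b)$, and so
$$\ell\,\varepsilon_f(o)\,b=\ell\,(x_ux_vc-x_vx_uc)\,\pi_f(b)=0 .$$
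By (PD), $\ell\varepsilon_f(o)=0$. Using $\iota_o$, we regard $\varepsilon_f$ as a function $O\to\mathcal H$. By Lemma 7, its values lie in the fixed subspace
$$\mathcal H_f=\{\eta\in\mathcal H:x_w\eta=0\text{ for all }w\notin V_f\}.$$

**Step 2: polynomiality.** Let $g\in S[t]$ be homogeneous of degree $n$, where $t$ has degree one. We claim that
$$\sum_{f\in\mathcal F}g(\hat f)\,\varepsilon_f\quad\text{is given on }O\text{ by an element of }S_{n-1}\otimes\mathcal H. \tag{12}$$

Since $x_uc,x_vc\in N_{k-1}=G_{k-1}$, we can form
$$z=X_u\,g(\mathsf T)(x_vc)-X_v\,g(\mathsf T)(x_uc)\in F_{k+n}.$$
Its image in $N$ is $x_ug(y)x_vc-x_vg(y)x_uc=0$. Thus $z\in Z$. By (10),
$$z(o)=\sum_f g(\hat f)(o)\,\varepsilon_f(o)\quad\text{in }A_o^k .$$

Extend a basis $z_1,\dots,z_a$ of $\mathcal H$ to a homogeneous $S$-basis $z_1,\dots,z_b$ of $Z$. Write $z=\sum\gamma_iz_i$ with homogeneous $\gamma_i\in S$. The $z_i$ are independent over $S$, so their coordinate matrix in $F$ has a nonzero homogeneous maximal minor. The vectors $z_i(o)$ are therefore linearly independent on a dense open subset of $O$.

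By Step 1, $z(o)$ lies in the span of $z_1(o),\dots,z_a(o)$. Hence $\gamma_i=0$ for $i>a$. The remaining $\gamma_i$ have degree $n-1$. This proves (12).

Now apply (12) to $g=\prod_{f'\ne f}(t-\hat f')$. It shows that $\varepsilon_f$ is given by an element of $\operatorname{Frac}(S)\otimes\mathcal H_f$ that is homogeneous of degree $-1$, with denominator dividing $\prod_{f'\neq f}(\hat f-\hat f')$. We identify $\varepsilon_f$ with this element. By homogeneity, (12) then says that $\sum_f g(\hat f)\varepsilon_f\in S\otimes\mathcal H$.

**Step 3: there are no poles.** Suppose that $\varepsilon_f\ne0$. Since its degree is negative, it has a pole along $\hat h=0$ for some $h=f-f'$ with $f'\in\mathcal F\setminus\{f\}$. Put
$$\mathcal C=\{e\in\mathcal F:e-f\in\mathbb Rh\}.$$
Let $n\ge1$ be the largest order of a pole along $\hat h=0$ among the $\varepsilon_e$, $e\in\mathcal C$. The leading coefficients
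$$r_e=(\hat h^n\varepsilon_e)\bmod\hat h\ \in\ \operatorname{Frac}(S/\hat hS)\otimes\mathcal H_e\qquad(e\in\mathcal C)$$
are not all zero.

Apply (12) to $g=\prod_{e\in\mathcal F\setminus\mathcal C}(t-\hat e)$. It shows that $\sum_{e\in\mathcal C}g(\hat e)\varepsilon_e$ is a polynomial. Modulo $\hat h$, all the factors $g(\hat e)$ with $e\in\mathcal C$ equal the same nonzero element $g(\hat f)$. Multiplying by $\hat h^n$ and reducing modulo $\hat h$ therefore gives
$$\sum_{e\in\mathcal C}r_e=0. \tag{13}$$

Let $w$ be a vertex with $h(p_w)\ne0$. The values $e(p_w)$, $e\in\mathcal C$, are distinct. So $w$ belongs to at most one of the sets $V_e$, $e\in\mathcal C$. Hence $x_wr_e=0$ for all but at most one $e\in\mathcal C$, and (13) shows that it holds for that one too.

By (9), which remains valid after extending scalars, every $r_e$ is zero. This is a contradiction.

Thus all $\varepsilon_f$ vanish, and (7) holds for every $o\in O$. This proves Proposition 5 and completes the proof of Theorem 2. $\square$
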